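# Nonlinear Mean Field Games: A Sharp Criterion for the Direct Approach

Claude

*Autonomous unpublished manuscript*

**Abstract.** For linear quadratic (LQ) mean field games, Huang and Zhou proved that the $N$-player games obey uniform bounds exactly when a non-symmetric Riccati equation is solvable. We obtain a necessary and sufficient condition for nonlinear games on the torus with smooth data and independent noises. No monotonicity, potential structure or short horizon is assumed. If an operator Riccati equation is solvable along every mean field equilibrium, then the closed-loop value functions and all their spatial derivatives have complete expansions in $1/N$. Otherwise no subsequence of them has a modulus of continuity $o(r^{1/3})$, where $r$ is the fraction of displaced players. The exponent $1/3$ is sharp. We deduce that convergence of the $N$-player games and uniqueness in the fixed point approach are equivalent, once both are required to persist under small changes of the cost. Finally, the $N$-player equilibria cannot approach a mean field equilibrium faster than $N^{-1/3}$ if its Riccati solution escapes at an interior time.

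## I. Introduction

A mean field game (MFG) can be reached in two ways. In the direct approach one solves the $N$-player game and lets $N\to\infty$ [2]. In the fixed point approach one requires a population flow to be reproduced by the best response to it [3]. Huang and Zhou [1] asked how the scopes of these approaches compare. For LQ models they called the games *asymptotically solvable* if the feedback Nash solutions satisfy a uniform $l_1$ bound, and characterized this property by a non-symmetric Riccati equation. They also found models whose fixed point problem is uniquely solvable although the Riccati solution escapes.

For nonlinear models, the known estimates rest on sufficient conditions. Cardaliaguet, Delarue, Lasry and Lions [4] proved convergence from a smooth solution of the master equation. The same hypothesis gives a central limit theorem [5] and sharp propagation of chaos [6]. The original program of Lions calls for bounds on the value functions themselves, namely $|D_jv^{N,i}|+|D_jD_iv^{N,i}|\le C/N$ for $j\ne i$. Under semimonotonicity, and without symmetry, Cirant and Redaelli [7] proved the first bound and a mean square form of the second; see also [8]. Without monotonicity, the master equation is solvable until its Lipschitz norm blows up [9]. Limits of closed-loop equilibria are weak mean field equilibria [10], and the selected equilibrium is known in certain classes [11]–[13].

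To our knowledge, no necessary and sufficient condition for uniform estimates on a nonlinear Nash system has been given. Our contributions are as follows.

1. We characterize asymptotic solvability by an operator Riccati equation. A uniform modulus $o(r^{1/3})$ already implies it, and a modulus $O(r^{1/3})$ does not. In particular, classical solvability of the master equation is necessary as well as sufficient.
2. Under this condition we expand the Nash system to every order in $1/N$ and bound all spatial derivatives at their natural scale. This includes both bounds in the program of Lions.
3. We show that asymptotic solvability is equivalent to robust uniqueness of mean field equilibria. It is also equivalent to robust convergence of the Nash system, with no rate assumed.
4. We treat a single equilibrium on an arbitrary horizon, where the master equation need not have a global solution. If its Riccati equation is solvable, local convergence improves to the complete expansion. If the Riccati solution escapes at an interior time, the rate $N^{-1/2}$ is impossible.

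Several tools come from earlier work. The link between the Riccati equation and the master equation is the method of characteristics. Linearized stability and unique continuation of Lions–Malgrange type [18] were used for potential games and mean field control in [14], [15]. Localization around a trajectory was used for mean field control in [16]. The energy estimate in Appendix B is that of [4], and expansions in $1/N$ for uncontrolled particle systems appear in [17]. We do not treat common noise or unbounded data, and we do not settle the selection conjecture of [13].

We use the following notation. The Sobolev space $\mathbb H^s$ on $\mathbb T^d$ has norm $\|\cdot\|_s$, and $\langle\cdot,\cdot\rangle$ is the distributional pairing. Fix an integer $s_0>d/2+3$. Unless $s$ is said to vary over integers $s\ge s_0$, we take $s=s_0$. The set $\mathcal P$ of probability measures is compact in $\mathbb H^{-s}$, and $m_{\mathbf x}=\frac1N\sum_j\delta_{x_j}$. We write $\partial_\mu$ for the Fréchet derivative in the measure variable, and $D_\mu W(\mu,y)=D_y[\partial_\mu W\,\delta_y]$. Constants $c,C>0$ never depend on $N$.

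Section II presents the model, and Section III characterizes asymptotic solvability. Section IV studies a single equilibrium. Section V compares the two approaches, and Section VI proves sharpness. Section VII concludes.

## II. The Nash Game and Its Limit Equations

### A. The $N$-Player Game

Player $i$ controls a state in $\mathbb T^d$ given by
$$dX^i_t=b(X^i_t,\alpha^i_t,m^N_t)\,dt+\sqrt2\,dW^i_t,\qquad m_t^N=m_{\mathbf X_t},$$
where the Brownian motions are independent. Its cost is $\mathbb E[\int\ell(X^i_t,\alpha^i_t,m^N_t)dt+G(X^i_T,m^N_T)]$. Put $H(x,p,\mu)=\sup_a(-b\cdot p-\ell)$. Throughout we assume:

**(A1)** $H$ and $G$ are defined for all distributions $\mu$. For every $s$ they are $C^\infty$ on $\mathbb T^d\times\mathbb R^d\times\mathbb H^{-s}$ and $\mathbb T^d\times\mathbb H^{-s}$, respectively.

**(A2)** $|D_xH(x,p,\mu)|\le C(1+|p|)$ for $\mu\in\mathcal P$.

These assumptions allow $H=\frac12|p|^2-b_0(x,\mu)\cdot p-F(x,\mu)$, where $b_0$ and $F$ are smooth functions of smooth moments or convolutions of $\mu$.

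Feedback Nash equilibria are determined by the Nash system for $v^i=v^{N,i}$:
$$\begin{cases}-\partial_tv^i-\sum_j\Delta_jv^i+H(x_i,D_iv^i,m_{\mathbf x})+\sum_{j\ne i}H_p(x_j,D_jv^j,m_{\mathbf x})\cdot D_jv^i=0,\\ v^i(T,\mathbf x)=G(x_i,m_{\mathbf x}).\end{cases}\tag{1}$$
For fixed $N$ this is a smooth semilinear system on a torus, so a classical solution is unique and smooth. The equilibrium state $\mathbf X$ has generator
$$\mathcal L=\sum_j\big[\Delta_j-H_p(x_j,D_jv^j,m_{\mathbf x})\cdot D_j\big].$$

The next condition is imposed only where stated.

**(A3)** On $\mathbb T^d\times\mathbb R^d\times\mathcal P$, the derivatives $H_p,H_{pp}$ are bounded, and every derivative of $H$ grows at most polynomially in $p$.

Under (A3) the nonlinearity in (1) has linear growth, so (1) is solvable on $[0,T]$ for every $N$. Multiplying $H$ by a cutoff in $p$ produces (A3) and preserves (A2) with the same constant.

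### B. The Limit Equations

A solution of the fixed point problem from $(\tau,\mu)\in[0,T]\times\mathcal P$ is a pair $Z=(u,m)$ on $[\tau,T]$ satisfying
$$\begin{cases}-\partial_tu-\Delta u+H(x,Du,m_t)=0,&u_T=G(\cdot,m_T),\\ \partial_tm-\Delta m-\operatorname{div}(mH_p(x,Du,m_t))=0,&m_\tau=\mu.\end{cases}\tag{2}$$
The master equation for $U(t,x,\mu)$, with $U(T)=G$, is
$$-\partial_tU-\Delta_xU+H(x,D_xU,\mu)+\int\big[H_p(y,D_xU(t,y,\mu),\mu)\cdot D_\mu U-\operatorname{div}_yD_\mu U\big]\mu(dy)=0.\tag{3}$$
A classical solution has a continuous linear derivative in $\mu$, and all derivatives appearing in (3) are continuous.

Along a solution $Z$, define $\Gamma=\partial_\mu G(\cdot,m_T)$ and
$$\mathcal Aw=-H_p\cdot Dw,\qquad \mathcal Q\rho=-\partial_\mu H\,\rho,$$
$$\mathcal Mw=\operatorname{div}(mH_{pp}Dw),\qquad \mathcal B\rho=\operatorname{div}(\rho H_p+m\,\partial_\mu H_p\,\rho).$$
The linearization of (2) is
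$$-\dot w=(\Delta+\mathcal A)w+\mathcal Q\rho,\qquad \dot\rho=(\Delta+\mathcal B)\rho+\mathcal Mw,\qquad w_T=\Gamma\rho_T.\tag{4}$$
We call $t$ a *conjugate time* of $Z$ if (4) has a nonzero solution on $[t,T]$ with $\rho_t=0$.

The Riccati equation along $Z$ is
$$-\dot K=(\Delta+\mathcal A)K+K(\Delta+\mathcal B)+K\mathcal MK+\mathcal Q,\qquad K_T=\Gamma.\tag{5}$$
Here $K$ must be a $C^1$ family of bounded operators $\mathbb H^{-s}\to\mathbb H^s$ for every $s$. For LQ data, the mixed derivative $D_xD_y$ of its kernel is formally twice the matrix $\Lambda_2$ of [1]. We also use the adjoint problem
$$-\dot\psi=(\Delta+\mathcal B^*)\psi+\mathcal Q^*\sigma,\quad \dot\sigma=(\Delta+\mathcal A^*)\sigma+\mathcal M^*\psi,\quad\psi_T=\Gamma^*\sigma_T,\quad\sigma_\tau=0.\tag{6}$$

Let $\mathcal X=C([\tau,T];\mathbb H^{s+1}\times\mathbb H^{-s})$. When $\tau$ varies, we rescale time to $[0,1]$. Put $\iota\mu=(0,e^{(t-\tau)\Delta}\mu)$ and $\jmath\phi=(e^{(T-t)\Delta}\phi,0)$. Then (2) reads $\mathcal F_\tau(Z)=\iota\mu$, where
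$$\mathcal F_\tau(Z)_t=\Big(u_t-e^{(T-t)\Delta}G(\cdot,m_T)+\int_t^Te^{(r-t)\Delta}H\,dr,\ \ m_t-\int_\tau^te^{(t-r)\Delta}\operatorname{div}(m_rH_p)\,dr\Big).$$
The next four lemmas are proved in Appendix A.

**Lemma 1.** All solutions of (2) satisfy $|Du|\le R$ and $\|u_t\|_k\le C_k$ for every $k$, and the set of solution triples $(\tau,\mu,Z)$ is compact. The map $\mathcal F_\tau$ is $C^\infty$, with derivatives continuous in $(\tau,Z)$. At a solution, $L=D\mathcal F_\tau(Z)$ is Fredholm of index zero, and it is invertible if and only if $\tau$ is not conjugate.

**Lemma 2.** Two solutions of (2) that agree, in both components, at one endpoint of the time interval coincide. The same holds for solutions of the differential equations in (4), and for those in (6).

**Lemma 3.** Suppose $\tau$ is conjugate, and let $\mathcal N=\ker L$. Then (6) has a solution with $\psi_\tau$ nonconstant. There are spaces $\mathcal V,\mathcal W$ of smooth functions, both of dimension $\dim\mathcal N$, such that the elements of $\mathcal V$ have mean zero and
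$$\mathcal X=\operatorname{Ran}L\oplus\iota\mathcal V=\operatorname{Ran}L\oplus\jmath\mathcal W.$$

Let $\Omega\subset[\tau,T]\times\mathcal P$ be relatively open. A *regular branch* on $\Omega$ is a continuous family of solutions $Z^{t,\mu}$, $(t,\mu)\in\Omega$, which have no conjugate times and which is closed under restriction to later times. Its value function is $U(t,\cdot,\mu)=u_t^{t,\mu}$.

We write $W\in\mathcal S(\Omega)$ if, for every $s$, the map $(t,\mu)\mapsto W(t,\cdot,\mu)\in\mathbb H^s$ extends locally to $[\tau,T]\times\mathbb H^{-s}$ as a map that is $C^\infty$ in $\mu$, with all derivatives continuous in $(t,\mu)$.

**Lemma 4.** Let $Z=(u,m)$ be a solution on $[\tau,T]$.

i) Equation (5) is solvable on $[\tau,T]$ if and only if $Z$ has no conjugate time.

ii) If no solution has a conjugate time in $[\tau,T]$, then (2) has exactly one solution from each point of $[\tau,T]\times\mathcal P$. These solutions form a regular branch.

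iii) If $Z$ has no conjugate time, then for every large $\Lambda$ and some $\kappa_0>0$ it belongs to a regular branch on $\{\beta<\kappa_0\}$, where
$$\beta(t,\mu)=e^{-\Lambda t}\|\mu-m_t\|_{-s}^2.\tag{7}$$
The Lipschitz constant of $\mu\mapsto U(t,\cdot,\mu)\in\mathbb H^{s+1}$ is independent of $\Lambda$.

iv) The value function of a regular branch belongs to $\mathcal S(\Omega)$ and solves (3). Along the branch, $\partial_\mu U=K$ on distributions of mean zero.

## III. Asymptotic Solvability

The following is the nonlinear counterpart of the $l_1$ condition in [1].

**Definition 5.** The games are *asymptotically solvable* if there is $N_0$ such that (1) has a solution on $[0,T]$ for all $N\ge N_0$ and
$$\sup_{N\ge N_0}\ \sup_{i,t,\mathbf x}\ \sum_{j=1}^N|D_jv^{N,i}(t,\mathbf x)|<\infty.$$

**Theorem 6.** The following statements are equivalent.

(a) The games are asymptotically solvable.

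(b) Along every solution of (2), from any $(\tau,\mu)$, the Riccati equation (5) is solvable on $[\tau,T]$.

(c) There are a nondecreasing function $\omega(r)=o(r^{1/3})$ as $r\downarrow0$, and numbers $\epsilon_N\to0$, with the following property. For infinitely many $N$, (1) has a solution on $[0,T]$ such that
$$|v^{N,1}(t,\mathbf x)-v^{N,1}(t,\mathbf y)|\le\omega(k/N)+\epsilon_N\tag{8}$$
whenever $x_1=y_1$ and $\mathbf x,\mathbf y$ differ for at most $k$ players.

(d) The master equation has a classical solution on $[0,T]\times\mathbb T^d\times\mathcal P$.

Sufficiency of (b) follows from a stronger result. For a partial derivative $\partial^\alpha$ in $\mathbf x$, let $q_i(\alpha)$ be the number of players $j\ne i$ whose variables occur in it.

**Theorem 7.** Suppose (b) holds, and let $U_0=U$ be given by Lemma 4 ii). Then (1) is solvable for all large $N$. There are $U_1,U_2,\ldots\in\mathcal S([0,T]\times\mathcal P)$ such that, for all $n$ and $\alpha$,
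$$\Big|\partial^\alpha\Big(v^{N,i}(t,\mathbf x)-\sum_{l=0}^nN^{-l}U_l(t,x_i,m_{\mathbf x})\Big)\Big|\le C_{n,|\alpha|}\,N^{-n-1-q_i(\alpha)}.\tag{9}$$
In particular, $|\partial^\alpha v^{N,i}|\le C_{|\alpha|}N^{-q_i(\alpha)}$.

*Proof.* See Appendix B. ∎

For necessity, suppose (b) fails. By Lemmas 1 and 4, there is a largest time $t^*<T$ that is conjugate for some solution. Let $Z^*=(u^*,m^*)$ be such a solution, starting from $(t^*,\mu^*)$. The function $U$ is defined for $t>t^*$.

The main idea is a parity argument. Move $Z^*$ by $z$ and by $-z$ along the kernel of $L$. The resulting changes of initial measure vanish to first order and agree to second order, so they differ by $O(|z|^3)$. We must also keep these measures nonnegative, since $\mu^*$ may be a Dirac mass.

**Proposition 8.** i) For $t>t^*$ close to $t^*$,
$$\sup_x\int|D_\mu U(t,x,m^*_t,y)|\,m^*_t(dy)\ge\frac{c}{t-t^*}.$$

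ii) The function
$$\omega^*(r)=\sup\{\|U(t,\cdot,\mu)-U(t,\cdot,\mu')\|_\infty:\ t>t^*,\ \|\mu-\mu'\|_{TV}\le r\}$$
is not $o(r^{1/3})$.

*Proof.* i) Take $0\ne(w,\rho)\in\mathcal N$. By Lemma 2, $w_{t^*}\ne0$. The equation for $\rho$ has the form
$$\partial_t\rho-\Delta\rho-\operatorname{div}(\rho H_p)=\operatorname{div}(m^*\xi)$$
with $\xi$ bounded. Let $P_{r,t}$ be the transition operator of the diffusion with drift $-H_p$. This drift is Lipschitz, so $|DP_{r,t}f|\le CP_{r,t}|Df|$. Hence
$$|\langle f,\rho_t\rangle|=\Big|\int_{t^*}^t\langle\xi_r\cdot DP_{r,t}f,m^*_r\rangle dr\Big|\le C(t-t^*)\langle|Df|,m_t^*\rangle.$$
Apply this to the kernel of $K_t$ and use $w_t=K_t\rho_t$.

ii) Suppose that $\omega^*(r)=o(r^{1/3})$, and put $\omega(r)=\omega^*(2r)$.

*Step 1.* By compactness, a solution exists from every $(t^*,\mu)$. Duhamel's formula gives $\|m_t-e^{(t-t^*)\Delta}\mu\|_{TV}\le C\sqrt{t-t^*}$, and $u_t=U(t,\cdot,m_t)$ for $t>t^*$. Letting $t\downarrow t^*$, we find that any solutions from $(t^*,\mu)$ and $(t^*,\mu')$ satisfy
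$$\|u_{t^*}-u'_{t^*}\|_\infty\le\omega(\|\mu-\mu'\|_{TV}).\tag{10}$$
By Lemma 2 the solution from $(t^*,\mu)$ is unique. By compactness it depends continuously on $\mu$.

*Step 2.* By Lemma 2, $|z|=\|w_{t^*}\|_\infty$ is a norm on the elements $z=(w,\rho)$ of $\mathcal N$. Let $\Pi$ be a bounded projection onto $\mathcal N$.

Choose a smooth probability density $\lambda\ge1/2$ with $\iota(\lambda-\mu^*)\notin\operatorname{Ran}L$. By Lemma 3, either $1$ or its sum with a small element of $\mathcal V$ will do. Put $\mu_\kappa=(1-\kappa)\mu^*+\kappa\lambda$.

By Lemma 3 and the inverse function theorem, the equations
$$\mathcal F_{t^*}(Z)=\iota(\mu_\kappa+\nu),\qquad\Pi(Z-Z^*)=z$$
have a unique solution $(Z,\nu)\in\mathcal X\times\mathcal V$ near $(Z^*,0)$, and it is smooth in small $(z,\kappa)$. Differentiation gives
$$Z(z,\kappa)=Z^*+z+O(|z|^2+|\kappa|),\qquad\partial_z\nu(0,0)=0,\qquad\partial_\kappa\nu(0,0)\ne0.$$

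*Step 3.* For small $\kappa>0$, Step 1 shows that the solution from $(t^*,\mu_\kappa)$ is $Z(z_\kappa,\kappa)$, where $z_\kappa\to0$ and $\nu(z_\kappa,\kappa)=0$. Expanding the last identity gives $\kappa\le C|z_\kappa|^2$.

Comparing with $Z^*$ in (10) now yields $|z_\kappa|\le2\omega(2\kappa)$. Thus $|z_\kappa|^3=o(\kappa)$. The terms of even degree in $z$ cancel in
$$\nu':=\nu(-z_\kappa,\kappa)-\nu(z_\kappa,\kappa)=O(\kappa|z_\kappa|+|z_\kappa|^3)=O(|z_\kappa|^3).$$
Since $\mu_\kappa\ge\frac\kappa2\,dx$ and $\|\nu'\|_\infty=o(\kappa)$, we have $\mu_\kappa+\nu'\in\mathcal P$. So $Z(-z_\kappa,\kappa)$ solves (2) from this measure. Applying (10) to $Z(\pm z_\kappa,\kappa)$ gives
$$0<|z_\kappa|\le\omega(C|z_\kappa|^3)=o(|z_\kappa|),$$
a contradiction. ∎

*Proof of Theorem 6.* By Lemma 4 and Theorem 7, (b) implies (a), (c) and (d). Suppose (b) fails. Theorem 7 applies on $[t,T]$ for every $t>t^*$, and by uniqueness it describes any solution of (1) there.

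Under (a), let $N\to\infty$ in (9) with $n=0$ and $|\alpha|=1$. This bounds $\int|D_\mu U|\,d\mu$ uniformly for $t>t^*$, contrary to Proposition 8 i).

Under (c), take measures with $\|\mu-\mu'\|_{TV}\le r$. They have a common part of mass at least $1-r/2$. They are therefore limits of empirical measures of configurations that differ for at most $rN$ players and have a prescribed $x_1=y_1$. Hence $\omega^*\le\omega$, contrary to Proposition 8 ii).

Under (d), let $V$ be a classical solution and let $(u,m)$ solve (2). By the chain rule, $z_t=u_t-V(t,\cdot,m_t)$ satisfies $z_T=0$ and $|\partial_tz+\Delta z|\le C\|Dz_t\|_\infty$. Duhamel's formula and Gronwall's lemma give $z=0$. So $U=V$ for $t>t^*$ and $\omega^*(r)\le Cr$, again a contradiction. ∎

## IV. A Single Equilibrium on an Arbitrary Horizon

When (b) fails, the Riccati equation may still be solvable along some equilibria.

We say that the Nash system *converges on* $\Omega$ if there is a continuous $V$ such that $v^{N,i}(t,\mathbf x)-V(t,x_i,m_{\mathbf x})\to0$ uniformly over $i$ and $(t,m_{\mathbf x})\in\Omega$. A subsequence is allowed, and conclusions then refer to that subsequence.

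Fix a solution $(u,m)$ on $[\tau,T]$. For the $N$-player equilibrium started at time $\tau$, put
$$a_N^2=\sup_{\tau\le t\le T}\mathbb E\|m^N_t-m_t\|_{-s}^2.$$

**Theorem 9.** Assume (A3).

i) Suppose (5) is solvable on $[\tau,T]$ and the Nash system converges on a neighborhood of the curve $(t,m_t)$. Then, on a smaller neighborhood, the limit is the function $U$ of Lemma 4 iii), and (9) holds for all $n$ and $\alpha$. For independent initial states with law $m_\tau$, we have $a_N\le CN^{-1/2}$.

ii) Suppose $(u,m)$ has a conjugate time in $(\tau,T)$. Then $a_N\ge cN^{-1/3}$ for all large $N$, whatever the joint law of the initial states.

*Proof.* See Appendix C. ∎

**Remark 1.** Part ii) covers the nonlinear version of the situation found in [1], where the fixed point problem is solvable at the initial time but the Riccati solution escapes later. The $N$-player game cannot have mean square fluctuations of the central limit size around such an equilibrium, even if the equilibrium is unique.

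## V. Relation to the Fixed Point Approach

For terminal costs satisfying (A1), define the $C^1$ distance
$$\|\tilde G-G\|_*=\sup_{\mu\in\mathcal P}\Big(\|(\tilde G-G)(\cdot,\mu)\|_{s+2}+\|\partial_\mu(\tilde G-G)(\cdot,\mu)\|_{\mathbb H^{-s}\to\mathbb H^{s+2}}\Big).$$
A property holds *robustly* if it holds for all $\tilde G$ sufficiently close to $G$.

**Theorem 10.** Each of the following is equivalent to asymptotic solvability.

(e) Robustly, (2) has a unique solution from every $(\tau,\mu)$.

(f) Robustly, (1) has solutions for infinitely many $N$, with $D_iv^{N,i}$ uniformly bounded, that converge on $[0,T]\times\mathcal P$.

The proof uses the following construction.

**Proposition 11.** If (b) fails, there are $\tilde G$ arbitrarily close to $G$ for which (2) has two distinct solutions from the same initial point, neither having a conjugate time.

*Proof.* *Step 1.* Take a solution $Z=(u,m)$ that starts at its last conjugate time $\tau$. By Lemma 2, the map $(w,\rho)\mapsto\rho_T$ is injective on $\mathcal N$. Choose a finite rank operator $k$, with smooth kernel and range $\mathcal W$, that is injective on these $\rho_T$.

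The pair $Z$ remains a solution for the cost $G+\theta k(\mu-m_T)$, and $L$ becomes $(w,\rho)\mapsto L(w,\rho)-\theta\jmath k\rho_T$. By Lemma 3 this operator is injective for $\theta\ne0$. So $\tau$ is not conjugate for $\theta\neq0$.

If there are arbitrarily small $\theta>0$ with no conjugate time, leave $G$ and $\tau$ unchanged. Otherwise take a small $\theta_1>0$ with a conjugate time $t_1>\tau$. Let $\theta_*\in(0,\theta_1]$ be the least $\theta\ge0$ with a conjugate time $t'\in[t_1,T]$. Replace $G$ by $G+\theta_*k(\mu-m_T)$ and $\tau$ by $t'$, and redefine $\mathcal N,\mathcal W$ accordingly.

In both cases $\tau$ is now conjugate. Moreover, there are arbitrarily small $\theta$ such that replacing $\Gamma$ by $\Gamma+\theta k$ removes all conjugate times from $[\tau,T]$.

*Step 2.* Take $0\ne(w,\rho)\in\mathcal N$. Apply the inverse function theorem as in Proposition 8, with $\jmath\mathcal W$ in place of $\iota\mathcal V$. This gives solutions
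$$Z^\epsilon=Z+\epsilon(w,\rho)+O(\epsilon^2)$$
from $(\tau,m_\tau)$ for terminal costs $G+\phi_\epsilon$, where $\phi_\epsilon\in\mathcal W$ is $O(\epsilon^2)$.

Let $\pi$ be a finite vector of smooth moments through which $k$ factors, chosen so that $|\pi\rho_T|=2$. Let $\zeta$ be smooth, supported in the unit ball, and equal to $1$ near $0$. Define
$$\tilde G=G+\zeta\Big(\frac{\pi(\mu-m_T)}\epsilon\Big)\theta k(\mu-m_T)+\zeta\Big(\frac{\pi(\mu-m^\epsilon_T)}\epsilon\Big)\big[\phi_\epsilon+\theta k(\mu-m_T^\epsilon)\big].$$
Then $\|\tilde G-G\|_*\le C(|\theta|+\epsilon)$. Both $Z$ and $Z^\epsilon$ are solutions for $\tilde G$, and $\partial_\mu\tilde G=\partial_\mu G+\theta k$ at both terminal measures.

Fix $\theta$ as in Step 1, so that $Z$ has no conjugate time. As $\epsilon\to0$, the linearized operators along $Z^\epsilon$ converge to those along $Z$, uniformly in the starting time. Thus $Z^\epsilon$ has no conjugate time for small $\epsilon$. ∎

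*Proof of Theorem 10.* We first show that (b) is an open condition. Suppose $G_n\to G$ and each $G_n$ has a solution starting at a conjugate time. The estimates of Lemma 1 are uniform up to $\mathbb H^{s+2}$, so a subsequence of these solutions converges to a solution for $G$. The operators $L$ converge in norm, so the limit also starts at a conjugate time. Hence (b) is open, and it implies (e) and (f) by Lemma 4 and Theorem 7.

If (b) fails, Proposition 11 contradicts (e). Suppose (f) holds, and take $\tilde G$ from that proposition. Cut off $H$ beyond both $R$ and the bound on $D_iv^{N,i}$, so that (A3) holds. Let $V$ be the limit of the Nash system. Theorem 9 i), applied to both solutions, gives $u_\tau=V(\tau,\cdot,m_\tau)=u^\epsilon_\tau$. This contradicts Lemma 2. ∎

## VI. A Scalar Example

**Proposition 12.** There is a game satisfying (A1)–(A3) that is not asymptotically solvable, although:

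- (2) has a unique solution from every initial point;
- the whole sequence of Nash systems converges on $[0,T]\times\mathcal P$;
- (8) holds with $\omega(r)=(12r)^{1/3}$.

*Proof.* Take $d=1$, $H(p)=\sqrt{1+p^2}$ and $\phi(x)=\cos2\pi x$. Let $u^\lambda$ solve the first equation in (2) with terminal value $\lambda\phi$. Put $q=\partial_\lambda u^\lambda$ and $\chi=-\partial_\lambda q$. Then
$$-q_t-q_{xx}+H'(u^\lambda_x)q_x=0,\qquad-\chi_t-\chi_{xx}+H'(u_x^\lambda)\chi_x=H''(u^\lambda_x)q_x^2,$$
with terminal values $\phi$ and $0$. Thus $|q|\le1$, $\chi\ge0$ and $\chi\not\equiv0$. The flow driven by $u^\lambda$ from $(t,\mu)$ satisfies $\langle\phi,m_T\rangle=\langle q(t,\cdot,\lambda),\mu\rangle$.

Choose a smooth $A(\lambda)>0$ that grows fast enough for $\chi/A$ to attain its maximum. Scale it so that this maximum equals $1$, attained at $(t_1,x_1,\lambda_1)$. Set
$$g(\lambda)=q(t_1,x_1,\lambda_1)-\int_{\lambda_1}^\lambda\big[A(l)+(l-\lambda_1)^2\big]dl,\qquad G(x,\mu)=g^{-1}(\langle\phi,\mu\rangle)\,\phi(x).$$
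The function $g$ is a diffeomorphism of $\mathbb R$, so (A1) holds.

Solutions from $(t,\mu)$ correspond to zeros of $f(\lambda)=\langle q(t,\cdot,\lambda),\mu\rangle-g(\lambda)$. Since $f'\ge(\lambda-\lambda_1)^2$, there is exactly one zero $\lambda(t,\mu)$. It is continuous in $(t,\mu)$, and
$$|\lambda(t,\mu)-\lambda(t,\mu')|^3\le12\|\mu-\mu'\|_{TV}.$$
So $U(t,\cdot,\mu)=u_t^{\lambda(t,\mu)}$ is continuous, with modulus $(12r)^{1/3}$ in total variation.

At $(t_1,\delta_{x_1})$ we have $f(\lambda_1)=f'(\lambda_1)=0$. Differentiating $u^\lambda$ and its flow in $\lambda$ shows that $t_1$ is conjugate. Let $t^*$ be the largest conjugate time of any solution, and take it as the time origin. Then (b) fails.

By Theorem 7, the Nash system converges to $U$ on $[t^*+h,T]\times\mathcal P$ for each $h>0$. The drift and running cost are bounded, so $v^i(t,\mathbf x)=\mathbb Ev^i(t+h,\mathbf X_{t+h})+O(h)$, and each player moves by $O(\sqrt h)$ in mean. Continuity of $U$ extends the convergence to $[t^*,T]\times\mathcal P$, and (8) follows. ∎

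Thus $o(r^{1/3})$ cannot be replaced by $O(r^{1/3})$ in (c), and robustness cannot be omitted from (e).

## VII. Conclusion

For smooth games on the torus, one Riccati equation decides whether the direct approach admits uniform estimates. When it is solvable along all equilibria, the Nash system has a complete expansion in $1/N$. When it is not, the regularity in the population is at best a cube root, and arbitrarily small changes of the cost destroy uniqueness. Identifying the selected equilibrium after the escape time remains open in general.

## Appendix A: Proofs of Lemmas 1–4

*Proof of Lemma 1.* Given $u$ and the drift, the forward equation is linear, and its unique mild solution is the law of the corresponding diffusion. So $m_t\in\mathcal P$. The maximum principle for $|Du|^2$ and (A2) give $|Du|\le R$.

The composition estimate in Sobolev spaces then gives $\|H(\cdot,Du,m_t)\|_k\le C_k(1+\|u_t\|_{k+1})$. Together with
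$$\|e^{t\Delta}f\|_{k+1}\le Ct^{-1/2}\|f\|_k$$
and Gronwall's lemma, this bounds every $\|u_t\|_k$. By (2), $Z$ is uniformly Lipschitz in time with values in $\mathbb H^{s+1}\times\mathbb H^{-s}$. Compactness follows from the Arzelà–Ascoli theorem.

Since $s>d/2$, the maps $(u,m)\mapsto H\in\mathbb H^s$ and $(u,m)\mapsto mH_p\in\mathbb H^{-s}$ are smooth. The two Duhamel integrals gain more than one derivative and are Hölder continuous in time. They are therefore compact into $\mathcal X$, and they depend on $\tau$ continuously in norm. The terminal term has the same properties because $G$ maps smoothly into $\mathbb H^{s+2}$.

Hence $L$ is the identity minus a compact operator. Its kernel consists of the solutions of (4) with $\rho_\tau=0$. By linear parabolic regularity, the kernel does not depend on $s$. ∎

*Proof of Lemma 2.* Suppose the solutions agree at the initial time, which we take to be $0$. Let $w$ be the difference of the backward components, and let $\varrho$ be the $\mathbb H^{-s}$ norm of the difference of the forward components. With $a=s$,
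$$\|\dot w+\Delta w\|_a\le C(\|w\|_{a+1}+\varrho),\qquad\varrho(t)\le C\int_0^t\frac{\|w_r\|_{a+1}+\varrho(r)}{\sqrt{t-r}}\,dr.\tag{A.1}$$
If they agree at the terminal time, reverse time, exchange the components and take $a=-s-1$. Then (A.1) holds again.

Let $\varphi(t)=\lambda(h-t)^2/2$. For $\xi\ge0$ and a scalar function $g$ vanishing at $0$ and $h$, integration by parts gives
$$\int_0^h|\dot g-(\xi+\dot\varphi)g|^2=\int_0^h\Big(|\dot g|^2+\big[(\xi+\dot\varphi)^2+\lambda\big]|g|^2\Big).$$
If $\lambda h\ge1+1/(4h)$, then $1+\xi\le2h[(\xi+\dot\varphi)^2+\lambda]$. Apply these facts to the Fourier coefficients of $e^\varphi f$, where $f$ vanishes at $0$ and $h$. We obtain
$$\int_0^he^{2\varphi}\|f\|_{a+1}^2\le2h\int_0^he^{2\varphi}\|\dot f+\Delta f\|_a^2.$$

Take $f=\chi w$, where $\chi=1$ on $[0,h/2]$ and $\chi(h)=0$. Since $\varphi$ decreases, Young's convolution inequality applies to the second inequality in (A.1) with the weight $e^\varphi$. For $I=\int_0^{h/2}e^{2\varphi}(\|w\|_{a+1}^2+\varrho^2)$ we get
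$$I\le ChI+C_he^{2\varphi(h/2)},$$
with constants independent of $\lambda$. Fix $h$ with $Ch\le1/2$ and let $\lambda\to\infty$. Then $w$ and $\varrho$ vanish on $[0,h/2]$. Iteration completes the proof. ∎

*Proof of Lemma 3.* Let $\mathcal N'$ be the solution space of (6). The quantity $\langle\psi,\rho\rangle-\langle\sigma,w\rangle$ is constant along solutions of the differential equations in (4) and (6). Therefore $\iota\eta+\jmath\phi\in\operatorname{Ran}L$ implies
$$\langle\psi_\tau,\eta\rangle+\langle\sigma_T,\phi\rangle=0\qquad\text{for all }(\psi,\sigma)\in\mathcal N'.\tag{A.2}$$

If $\psi_\tau$ equals a constant $c$, Lemma 2 gives $(\psi,\sigma)\equiv(c,0)$, and the terminal condition forces $c=0$. If $\sigma_T=0$, then $\psi_T=0$, and again the solution vanishes. We can thus choose $\mathcal V$, of mean zero, and $\mathcal W$ in nondegenerate duality with the spaces of all $\psi_\tau$ and all $\sigma_T$.

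By (A.2), $\iota\mathcal V$ and $\jmath\mathcal W$ meet $\operatorname{Ran}L$ only at $0$. So $\dim\mathcal N'\le\operatorname{codim}\operatorname{Ran}L=\dim\mathcal N$. The operators in (6) have the same mapping properties as those in (4). Exchanging the two problems, without the mean zero requirement, gives the reverse inequality. ∎

*Proof of Lemma 4.* i) If $K$ solves (5) and $(w,\rho)$ solves (4), then $z=w-K\rho$ satisfies $-\dot z=(\Delta+\mathcal A+K\mathcal M)z$ and $z_T=0$. So $w=K\rho$, and $\rho$ solves a homogeneous forward equation. Hence no time is conjugate.

Conversely, define $K_t\eta=w_t$, where $(w,\rho)$ solves (4) on $[t,T]$ with $\rho_t=\eta$. This is a bounded operator for every $s$. It is norm continuous in $t$, because $\iota$ is norm continuous in the starting time when $\mathcal X$ is taken with index $s+1$. Differentiating $w_{t+h}=K_{t+h}\rho_{t+h}$ at $h=0+$ gives (5) for the right derivative. That derivative is continuous, so $K$ is $C^1$.

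ii) By compactness and the implicit function theorem, the number of solutions is finite and locally constant on the connected set $[\tau,T]\times\mathcal P$. It equals $1$ at time $T$.

iii) Apply the implicit function theorem uniformly in $t$. For $\mu$ near $m_t$, it gives a unique solution near $Z|_{[t,T]}$, which has invertible $L$ and is Lipschitz in $\mu$. On a smaller neighborhood, local uniqueness shows that restrictions of these solutions belong to the same family. The energy estimate in $\mathbb H^{-s}$ then gives
$$\frac d{dr}\|m_r^{t,\mu}-m_r\|_{-s}^2\le C\|m_r^{t,\mu}-m_r\|^2_{-s}.$$
So $\{\beta<\kappa_0\}$ is invariant for $\Lambda\ge C$ and small $\kappa_0$.

iv) The implicit function theorem at each index $s+1$ gives $U\in\mathcal S(\Omega)$ and identifies $\partial_\mu U$ with $K$. Differentiate $U(t+h,\cdot,m_{t+h}^{t,\mu})=u^{t,\mu}_{t+h}$ at $h=0+$. This gives (3) for the right time derivative, which is continuous. ∎

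## Appendix B: Proof of Theorem 7

Cut off $H$ for $|p|>R+1$. This does not change the solutions of (2), and now (A3) holds. Once (9) is proved for the modified system, we have $|D_iv^i|\le R+1$ for large $N$. So $v$ also solves the original system.

*Step 1: Correctors.* This step applies to any regular branch. Put $\varepsilon=1/N$ and substitute $W(t,x_i,m_{\mathbf x})$ for $v^i$ in (1). The left side becomes the following expression, evaluated at $(x,\mu)=(x_i,m_{\mathbf x})$:
$$\begin{aligned}&-\partial_tW-\Delta_xW+H(x,p(x),\mu)+\int\big[H_p(y,p(y),\mu)\cdot D_\mu W-\operatorname{div}_yD_\mu W\big]\mu(dy)\\&\quad-\varepsilon\int\operatorname{tr}D_\mu^2W(t,x,\mu,y,y)\,\mu(dy)-\varepsilon\big[2\operatorname{div}_xD_\mu W+H_p(x,p(x),\mu)\cdot D_\mu W\big]_{y=x}.\end{aligned}$$
Here $p(y)=D_xW(t,y,\mu)+\varepsilon D_\mu W(t,y,\mu,y)$.

Insert $W=\sum_{l\le n}\varepsilon^lU_l$ and expand in $\varepsilon$. The term of order zero is (3). The term of order $l\ge1$ is the linearization of (3) applied to $U_l$, minus a function $R_l\in\mathcal S(\Omega)$ determined by $U_0,\ldots,U_{l-1}$. Along $Z^{t,\mu}$, solve
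$$-\dot f_r=(\Delta+\mathcal A+K\mathcal M)f_r+R_l(r,\cdot,m_r^{t,\mu}),\qquad f_T=0,$$
and set $U_l(t,\cdot,\mu)=f_t$.

This is a linear backward parabolic equation whose coefficients are smooth in $\mu$ at every index $s$. Hence $U_l\in\mathcal S(\Omega)$. Also $U_l(r,\cdot,m_r^{t,\mu})=f_r$. Differentiating this identity as in Lemma 4 iv) shows that the term of order $l$ vanishes.

Thus $w^i=W(t,x_i,m_{\mathbf x})$ has the correct terminal value, and it solves (1) up to $O(N^{-n-1})$ uniformly on compact subsets of $\Omega$. The chain rule gives
$$|\partial^\alpha[U_l(t,x_i,m_{\mathbf x})]|\le CN^{-q_i(\alpha)}.\tag{B.1}$$

*Step 2: The error.* Put
$$e^i=v^i-w^i,\qquad\Theta=\frac1N\sum_i(e^i)^2,\qquad\mathcal E=\frac1N\sum_i|D_ie^i|^2.$$
Subtract the equations and use $|D_jw^i|\le C/N$ for $j\ne i$. This gives
$$|(\partial_t+\mathcal L)e^i|\le C\big(|D_ie^i|+\mathcal E^{1/2}+N^{-n-1}\big).$$
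By Young's inequality,
$$(\partial_t+\mathcal L)\Theta\ge\mathcal E-C\Theta-CN^{-2n-2}.\tag{B.2}$$
The maximum principle gives $\Theta\le CN^{-2n-2}$, and so $|e^i|\le CN^{-n}$.

*Step 3: Derivatives.* Let $M_k$ be the largest supremum norm of a spatial partial derivative, of order at most $k$, of any $v^i$. The maximum principle gives $M_0\le C$.

Write Duhamel's formula for (1) on $[t,(t+h)\wedge T]$. One partial derivative of the heat kernel at time $r$ has $L^1$ norm at most $Cr^{-1/2}$, independently of $N$. If the interval reaches $T$, differentiate the terminal data directly. By (A3),
$$M_1\le C+Ch^{-1/2}+Ch^{1/2}N(1+M_1),$$
$$M_k\le C+Ch^{-1/2}M_{k-1}+Ch^{1/2}N\big[(1+M_1)M_k+(1+M_{k-1})^{c_k}\big],\qquad k\ge2.$$
At each stage choose $h$ to be a sufficiently negative power of $N$. Then $M_k\le CN^{p_k}$, with $p_k$ independent of $n$.

Let $|\alpha|=k$. In the variables of the at most $k$ players occurring in $\alpha$, apply the interpolation inequality $\|f\|_{C^k}^2\le C\|f\|_\infty\|f\|_{C^{2k}}$. It gives $|\partial^\alpha e^i|\le CN^{(p_{2k}-n)/2}$. Use this bound with a sufficiently high order of expansion, and discard the extra terms by (B.1). This proves (9). ∎

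## Appendix C: Proof of Theorem 9

### A. An Auxiliary Player

We introduce a player who observes $\mathbf X$ but does not affect it. Its value $\mathcal U(t,x,\mathbf x)$ is the smooth solution of
$$-(\partial_t+\mathcal L+\Delta_x)\mathcal U+H(x,D_x\mathcal U,m_{\mathbf x})=0,\qquad\mathcal U(T)=G(x,m_{\mathbf x}).$$
Start $\mathbf X$ at any time $t_0\ge\tau$ with any law. Put $\bar u_t=\mathcal U(t,\cdot,\mathbf X_t)$ and
$$a^2=\sup_{t\ge t_0}\mathbb E\|m_t^N-m_t\|_{-s}^2\le C.$$
By Itô's formula,
$$d\bar u=[-\Delta\bar u+H(\cdot,D\bar u,m^N)]dt+dY,\qquad dY=\sqrt2\sum_jD_j\mathcal U\cdot dW^j.\tag{C.1}$$

Since $\mathcal L$ commutes with $D_x$, the maximum principle gives $|D_x\mathcal U|\le R$. Take expectations in the mild form of (C.1) and argue as in Lemma 1. This gives $\|\mathcal U(t,\cdot,\mathbf x)\|_k\le C_k$ for every $k$.

The Hamiltonians in (C.1) and (2) therefore differ by at most $C(\|\bar u-u\|_{s+1}+\|m^N-m\|_{-s})$ in $\mathbb H^s$. Apply Itô's formula to $\|\bar u-u\|_{s+1}^2$, absorb the extra derivative by the dissipation, and use Gronwall's lemma. We obtain
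$$\sup_t\mathbb E\|\bar u_t-u_t\|_{s+1}^2+\mathbb E\int_{t_0}^T\sum_j\|D_j\mathcal U\|_{s+1}^2dt\le Ca^2.\tag{C.2}$$

Next put
$$r^i=v^i-\mathcal U(t,x_i,\mathbf x),\qquad g_i=D_iv^i-D_x\mathcal U|_{x=x_i}=D_ir^i+D_i\mathcal U|_{x=x_i}.$$
Then $r^i(T)=0$. Suppressing the arguments $x_i$ and $m_{\mathbf x}$,
$$(\partial_t+\mathcal L)r^i=H(D_iv^i)-H(D_x\mathcal U)-H_p(D_iv^i)\cdot g_i-2\operatorname{tr}D_xD_i\mathcal U.$$
By (A3), the right side is bounded in absolute value by $C(|D_ir^i|+\|D_i\mathcal U\|_{s+1})$. Apply Itô's formula to $(r^i)^2$, sum over $i$ and use (C.2). With $\mathcal E_0=\frac1N\sum_i|g_i|^2$, this yields
$$\sup_t\frac1N\sum_i\mathbb E|r^i(t,\mathbf X_t)|^2+\mathbb E\int_{t_0}^T\mathcal E_0\,dt\le\frac{Ca^2}N.\tag{C.3}$$

Finally, in $\mathbb H^{-s}$,
$$dm^N=\big[\Delta m^N+\operatorname{div}(m^NH_p(\cdot,D\bar u,m^N))+\eta\big]dt+dY'.\tag{C.4}$$
Here $\|\eta\|_{-s}\le C\mathcal E_0^{1/2}$, the total drift is bounded, and the martingale $Y'$ has quadratic variation at most $C\,dt/N$.

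### B. Proof of Part ii)

Let $t^*>\tau$ be a conjugate time. Take the solution $(\psi,\sigma)$ on $[t^*,T]$ provided by Lemma 3. The measure $m_{t^*}$ has full support, so $\langle|D\psi_{t^*}|^2,m_{t^*}\rangle>0$. Also $\mathcal M^*\psi$ is bounded in $\mathbb H^{-s}$, so $\|\sigma_t\|_{-s}\le C(t-t^*)$.

Write $a=a_N$, which we may assume is small, and define
$$\Xi_t=\langle\psi_t,m_t^N-m_t\rangle-\langle\sigma_t,\bar u_t-u_t\rangle.$$
Expand (C.1), (C.4) and $G$ around $(u,m)$. By (6), all linear terms cancel, both in the drift of $\Xi$ and in $\Xi_T$. Thus
$$\Xi_T=\Xi_{t^*}+\int_{t^*}^Tq_t\,dt+I_T-J_T,$$
where
$$I_t=\int_{t^*}^t\langle\psi,dY'\rangle,\qquad J_t=\int_{t^*}^t\langle\sigma,dY\rangle.$$
The remaining terms are quadratic, apart from $\langle\psi,\eta\rangle$. So (C.2) and (C.3) give
$$\mathbb E|\Xi_T|+\mathbb E\int_{t^*}^T|q_t|dt\le C(a^2+aN^{-1/2}).$$
Conditioning at time $t^*$ gives the same bound for $\mathbb E|\Xi_{t^*}|$, and hence for $\mathbb E|I_T-J_T|$. Since $I-J$ is a martingale, the bound also holds at time $t^*+h$.

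By (C.2) and the estimate on $\sigma$, we have $\mathbb E|J_{t^*+h}|\le Cha$. The quadratic variation of $I$ is $\frac2N\int\langle|D\psi|^2,m^N\rangle dt$. For small $h$ and $a$, it follows that
$$\mathbb EI_{t^*+h}^2\ge ch/N,\qquad\mathbb EI_{t^*+h}^4\le C(h/N)^2.$$
Hölder's inequality gives $\mathbb E|I_{t^*+h}|\ge c\sqrt{h/N}$. Therefore
$$c\sqrt{h/N}\le C(a^2+aN^{-1/2}+ha).$$
Taking $h=N^{-1/3}$ gives $a\ge cN^{-1/3}$. ∎

### C. Proof of Part i)

Let $V$ be the limit of the Nash system, and let $U,\beta$ be as in Lemma 4 iii). Put
$$\mathcal E_1=\frac1N\sum_j|D_jv^j-D_xU(t,x_j,m_{\mathbf x})|^2.$$
The flux $\frac1N\sum_jH_p(x_j,D_jv^j,m_{\mathbf x})\delta_{x_j}$ differs from $m_tH_p(\cdot,Du_t,m_t)$ by at most $C(\|m_{\mathbf x}-m_t\|_{-s}+\mathcal E_1^{1/2})$ in $\mathbb H^{-s}$. For large $\Lambda$, the energy estimate for $\beta(t,m_{\mathbf x})$ therefore gives
$$(\partial_t+\mathcal L)\beta\le-\beta+C(\mathcal E_1+1/N),\qquad\sum_j|D_j\beta|^2\le C/N\tag{C.5}$$
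on $\Omega=\{\beta<\kappa_0\}$. Decrease $\kappa_0$ so that the Nash system converges on $\Omega$.

By (C.4), during a time $h$ the process $m^N$ moves by at most $Ch+o(1)$ in $\mathbb H^{-s}$, with probability tending to one.

*Step 1.* We show that $\|\mathcal U(t,\cdot,\mathbf x)-V(t,\cdot,m_{\mathbf x})\|_{s+1}\to0$ uniformly on compact subsets of $\Omega$.

Start from $(t,\mathbf x)$ and fix a small $h$ with $t+h\le T$. By (C.3),
$$\int|\bar u_{t+h}-V(t+h,\cdot,m^N_{t+h})|^2\,dm_{t+h}^N\to0$$
in probability.

Given a ball, take a smooth $f\ge0$, $f\not\equiv0$, supported in it. Solve $\partial_r\varphi+\Delta\varphi=\|H_p\|_\infty|D\varphi|$ with $\varphi_{t+h}=f$. The strong maximum principle gives $\min\varphi_t>0$. The process $\langle\varphi_r,m_r^N\rangle$ is nondecreasing up to a martingale of order $N^{-1/2}$. So, with probability tending to one, $m^N_{t+h}$ gives the ball a mass bounded below independently of the starting point.

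Equicontinuity in $x$ now gives $\|\bar u_{t+h}-V(t+h,\cdot,m^N_{t+h})\|_\infty\to0$ in probability. By (C.1), $\mathcal U(t,\cdot,\mathbf x)=\mathbb E\bar u_{t+h}+O(h)$. If $t+h>T$, use the terminal condition instead. Letting $N\to\infty$ and then $h\to0$ proves uniform convergence in the supremum norm. Interpolation gives convergence in $\mathbb H^{s+1}$. It also shows that
$$\Psi(t,\mu)=\|V(t,\cdot,\mu)-U(t,\cdot,\mu)\|_{s+1}^2$$
is continuous.

*Step 2.* We show that $\Psi=0$, by a sliding argument of Holmgren type.

Let $\hat u_t=U(t,\cdot,m^N_t)$, stopped on leaving a compact subset of $\Omega$. By (3) and (C.4), its drift is
$$-\Delta\hat u+H(\cdot,D\hat u,m^N)+\partial_\mu U\big[\operatorname{div}\big(m^N(H_p(D\bar u)-H_p(D\hat u))\big)+\eta\big]+O(1/N).$$
Apply Itô's formula to $\|\bar u-\hat u\|_{s+1}^2$, and use (C.3) and Step 1. For the stopped process started at $(t,\mathbf x)$, and $t'\ge t$,
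$$\Psi(t,m_{\mathbf x})\le C\,\mathbb E\Psi(t',m_{t'}^N)+o(1).\tag{C.6}$$
Moreover, $\mathcal E_1\le C\Psi+2\mathcal E_0+o(1)$.

Fix $0<\kappa<\kappa_0$, and suppose the closure of $\{\Psi>0\}$ meets $\{\beta\le\kappa\}$. Choose a point $(t_1,\mu_1)$ of this intersection with $t_1$ maximal. Then $\Psi(t_1,\mu_1)=0$. Indeed, either $t_1=T$, or the point is a limit of points of $\{\beta<\kappa\}$ with $t>t_1$.

Choose $h$ small and put $t'=(t_1+h)\wedge T$. From starting points sufficiently near $(t_1,\mu_1)$, the process stays until time $t'$ in a region where $\Psi$ is as small as we wish, with probability tending to one. There, (C.5) and (C.3) give
$$d\beta\le-(\beta-\kappa/2)\,dt,$$
up to terms whose integrals tend to zero in probability.

If $t'<T$, it follows that $\beta(t',m_{t'}^N)<\kappa$ with probability tending to one. On this event $\Psi(t',m^N_{t'})=0$, by maximality of $t_1$. If $t'=T$, then $\Psi(t',\cdot)=0$ by the terminal condition. In either case (C.6) shows that $\Psi$ vanishes near $(t_1,\mu_1)$, a contradiction. Hence $V=U$ on $\Omega$.

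*Step 3.* Construct $w^i,\Theta,\mathcal E$ on $\Omega$ as in Appendix B. Then (B.2) holds on compact subsets, and $\mathcal E_1\le2\mathcal E+CN^{-2}$.

Take $0<\kappa'<\kappa''<\kappa_0$ and a smooth nondecreasing $\chi$ with $\chi=0$ on $[0,\kappa']$ and $\chi(\kappa'')=1$. By (C.5),
$$(\partial_t+\mathcal L)\chi(\beta)\le C(\mathcal E+1/N).$$
By Step 2, $\gamma_N=\sup_{\beta\le\kappa''}e^{Ct}\Theta$ tends to zero. So, for large $N$,
$$(\partial_t+\mathcal L)\big[e^{Ct}\Theta-\gamma_N\chi(\beta)\big]\ge-C\big(\gamma_N/N+N^{-2n-2}\big).$$
The function in brackets is nonpositive when $t=T$ or $\beta=\kappa''$. The maximum principle gives
$$\sup_{\beta\le\kappa'}\Theta\le\frac CN\sup_{\beta\le\kappa''}\Theta+CN^{-2n-2}.$$
After $2n+2$ iterations, $\Theta\le CN^{-2n-2}$ on every compact subset of $\Omega$.

Moving a fixed number of players changes $m_{\mathbf x}$ by $O(1/N)$. So Step 3 of Appendix B applies and proves (9) on $\{\beta\le\kappa_0/2\}$. In particular, $\mathcal E_1\le CN^{-2}$ there.

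For independent initial states with law $m_\tau$, we have $\mathbb E\beta(\tau,m^N_\tau)\le C/N$. By (C.5), this bound persists for the process stopped when $\beta\ge\kappa_0/2$. Hence stopping has probability at most $C/N$, and $a_N^2\le C/N$. ∎
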